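\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{dfn}{\begin{trivlist}\item[]{\bf Definition}\em }{\end{trivlist}}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark} }{\end{trivlist}}
\newenvironment{exm}{\begin{trivlist}\item[]{\bf Example} }{\end{trivlist}}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\codim}{\mathrm{codim}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\db}{\bar{\partial}}

\begin{document}

\title{Distributions with few singularities on weak Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\theta$ be a twisted one-form of class $m$ on a weak Fano manifold $X$. We prove that either $\theta$ vanishes in codimension at most $2m+2$, or it is the pull-back of a contact form under a morphism from $X$ onto a Fano variety of dimension $2m+1$. The bound is sharp. In particular, every corank one subbundle of $TX$ comes from a contact structure. The integrable case $m=0$ is due to Druel and to Druel, Pereira, Pym, and Touzet.
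\end{abstract}

\section{Introduction}

This article determines the structure of codimension one distributions with few singularities on weak Fano manifolds, with no assumption on their integrability. We work over $\mathbb{C}$, and a projective manifold $X$ is called weak Fano if $-K_X$ is nef and big.

A codimension one distribution is the kernel of a non-zero twisted one-form $\theta\in\H^0(X,\Omega^1_X\otimes L)$. Its singular set $\Sigma$ is the zero set of $\theta$, and its {\em class\/} is the largest $m$ for which $\theta\wedge(d\theta)^m$ is not identically zero. Two extreme cases are understood.

When $m=0$ the distribution is a foliation. Jouanolou~\cite{jouanolou} showed that on projective space such a foliation is singular in codimension two. Druel~\cite{druel} proved that non-singular foliations on weak Fano manifolds are smooth fibrations, confirming a conjecture of Touzet for these manifolds. Recently Druel, Pereira, Pym, and Touzet~\cite{dppt} proved that if $m=0$ and $\codim\,\Sigma\geq 3$ then the foliation is given by a morphism $X\rightarrow\P^1$.

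At the other extreme, $\dim X=2m+1$ and $\theta\wedge(d\theta)^m$ has no zeros, so that $\theta$ is a contact form. By Kebekus, Peternell, Sommese, and Wi\'sniewski~\cite{kpsw}, a contact Fano manifold is either $\P(T\P^{m+1})$ or has Picard number one. Proofs of the LeBrun--Salamon conjecture have recently been announced~\cite{openai,hlw}; according to~\cite{openai}, every contact Fano manifold of dimension at least three is an adjoint variety.

What happens in between? The rank of $d\theta$ on $\ker\theta$ can jump even where $\theta$ does not vanish, so the methods used in the two extreme cases do not apply directly. Araujo, Corr\^ea, and Massarenti~\cite{acm} classified distributions of large index, but as far as we know the general problem has remained open, even when $\Sigma$ is empty. We solve it as follows.

\begin{dfn}
A contact Fano variety of dimension $2m+1$ is a normal projective variety $B$ with canonical Gorenstein singularities, together with an ample line bundle $A$ and a form $\eta\in\H^0(B_{\reg},\Omega^1\otimes A)$ such that $\eta\wedge(d\eta)^m$ has no zeros on $B_{\reg}$.
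\end{dfn}

These are singular contact varieties in the sense of \'Smiech~\cite{smiech}. They satisfy $-K_B=(m+1)A$, and the only one with $m=0$ is $\P^1$.

\begin{thm}
\label{main}
Let $X$ be a weak Fano manifold and let $\theta\in\H^0(X,\Omega^1_X\otimes L)$ be a non-zero form of class $m$. Suppose that the zero set of $\theta$ is empty or has codimension at least $2m+3$. Then there is a surjective morphism with connected fibres
$$\varphi:X\rightarrow B$$
onto a contact Fano variety $(B,A,\eta)$ of dimension $2m+1$, such that $L\cong\varphi^*A$ and $\theta=\varphi^*\eta$ over $B_{\reg}$.
\end{thm}

For $m=0$ this recovers the fibration of~\cite{dppt}. The number $2m+3$ cannot be lowered for any $m$, the variety $B$ can be singular, and the theorem fails if $-K_X$ is merely nef. As an application we classify the non-integrable plane fields on Fano threefolds; they live on exactly six families. We should add that Touzet's conjecture for arbitrary rationally connected manifolds is not settled here.

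The main difficulty is to show that $L$ is nef. For a foliation this follows because $L$ has degree zero on every curve contained in a leaf, but when $m>0$ a curve tangent to the distribution can have negative degree. We argue instead with the characteristic directions of $\theta$, namely the null directions of $d\theta$ on $\ker\theta$. If $L$ were negative on an extremal ray, the rational curves in that ray would sweep out an isotropic subvariety. Mori theory makes the fibres of its contraction so large that they contain a characteristic direction at a general point. A version of Bott's vanishing theorem~\cite{bott} then prevents $-L$ from being ample on these fibres.

Section~2 contains two vanishing lemmas for powers of $c_1(L)$. In Section~3 we study rational curves of negative degree and prove that $L$ is nef. Theorem~\ref{main} is proved in Section~4. Section~5 gives the examples, and Section~6 treats Fano threefolds.

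\section{Characteristic directions and Chern classes}

In this section $X$ is any projective manifold, $H$ is a very ample divisor, and $\theta\in\H^0(X,\Omega^1_X\otimes L)$ has class $m$ and zero set $\Sigma$. The empty set has infinite codimension by convention. Put $X^0=X\backslash\Sigma$. Over $X^0$ we have an exact sequence of vector bundles
$$0\rightarrow V\rightarrow TX\stackrel{\theta}{\rightarrow}L\rightarrow 0.$$
In local trivializations of $L$, the form $\theta$ is given by one-forms $\theta_i$ with $\theta_i=g_{ij}\theta_j$. The restrictions $d\theta_i|_V$ patch together to give the Levi form
$$\lambda\in\H^0(X^0,{\textstyle\bigwedge^2}V^*\otimes L).$$
It has rank $2m$ at a general point, and $\lambda^{m+1}=0$.

\begin{dfn}
The characteristic space at $x\in X^0$ is the kernel $K_x\subset V_x$ of $\lambda_x$. An irreducible subvariety $Z\subset X$ is integral if $\theta$ pulls back to zero on $Z_{\reg}$.
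\end{dfn}

The dimension of $K_x$ may jump, so these spaces do not form a subbundle. The tangent space of an integral subvariety at a smooth point in $X^0$ lies in $V$ and is isotropic for $\lambda$.

\subsection{Bott vanishing}

For a Pfaff system of constant class, vanishing theorems for the characteristic classes go back to Bott~\cite{bott} and Martinet~\cite{martinet}. We need a pointwise version, which allows the rank of $\lambda$ to vary.

Choose a $C^{\infty}$ section $u$ of $TX\otimes L^{-1}$ over $X^0$ with $\theta(u)=1$. Since $\theta$ is holomorphic, $\beta:=\db u$ is a $\db$-closed $(0,1)$-form with values in $V\otimes L^{-1}$. Write $\iota$ for contraction with $\beta$.

\begin{lem}
\label{form}
There is a $\db$-closed $(1,1)$-form $\gamma$ on $X^0$ whose Dolbeault class is a non-zero multiple of $c_1(L)$, and whose restriction to $V$ is $\iota\lambda$. In particular, the contraction of $\gamma$ with any vector of $K_x$ is zero.
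\end{lem}

\begin{prf}
Locally $u$ is given by vector fields $u_i$ with $\theta_i(u_i)=1$ and $u_i=g_{ij}^{-1}u_j$. Let $\alpha_i$ be the restriction of $d\theta_i(u_i,\cdot)$ to $V$. From $d\theta_i=dg_{ij}\wedge\theta_j+g_{ij}d\theta_j$ we get
$$\alpha_i-\alpha_j=-d\log g_{ij}|_V.$$
Using a partition of unity, choose $C^{\infty}$ forms $a_i$ of type $(1,0)$ with $a_i-a_j=-d\log g_{ij}$. The differences $\alpha_i-a_i|_V$ define a global $C^{\infty}$ section of $V^*$. Extend it to a $(1,0)$-form and add this to every $a_i$; we then have $a_i|_V=\alpha_i$.

The forms $\db a_i$ patch to a global form representing a non-zero multiple of $c_1(L)$. Its restriction to $V$ is $\db\alpha_i$, which equals $\iota\lambda$ up to sign because $d\theta_i$ is holomorphic. We fix the sign of $\gamma=\pm\db a_i$ accordingly. Finally, $\beta$ takes values in $V$, so $\lambda(\beta,\xi)=0$ for $\xi\in K_x$.
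\end{prf}

\begin{lem}
\label{bott}
Let $Z\subset X$ be an irreducible subvariety of dimension $d$, and let $0\leq\rho<d$. Suppose that $Z\cap\Sigma$ has codimension at least $\rho+2$ in $Z$, and that the map
$$T_xZ\rightarrow T_xX/K_x$$
has rank at most $\rho$ for general $x\in Z$. Then $L^{\rho+1}\cdot H^{d-\rho-1}\cdot Z=0$.
\end{lem}

\begin{prf}
Cut $Z$ by $d-\rho-1$ general members of $|H|$. The result $Z'$ has dimension $\rho+1$ and lies in $X^0$. At a general point $x$ of any component of $Z'$, the tangent space contains a non-zero vector of $K_x$. By Lemma~\ref{form}, the top degree form $\gamma^{\rho+1}$ vanishes on $Z'$ at $x$. Therefore $L^{\rho+1}\cdot Z'=0$.
\end{prf}

\subsection{Integral subvarieties}

The next lemma applies to subvarieties which meet $\Sigma$ badly, or lie inside it. For $m=0$ it is essentially the statement about curves tangent to a foliation in Section~2.2 of~\cite{dppt}.

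\begin{lem}
\label{integral}
Suppose that $\codim\,\Sigma\geq 2m+3$. If $Z\subset X$ is an integral subvariety of dimension $d>m$, then $L^{m+1}\cdot H^{d-m-1}\cdot Z=0$.
\end{lem}

\begin{prf}
We first work on $X^0$. Consider the algebra of $C^{\infty}$ forms of type $(0,q)$ with values in $\bigwedge^pV^*\otimes L^k$, summed over all $p$, $q$, and $k$. It is supercommutative for the degree $p+q$. The operator $\iota$ is an even derivation, and it commutes with $\db$ because $\db\beta=0$. Hence it acts as a derivation on cohomology.

Let $h$ be the class of $\gamma|_V$ in $\H^1(X^0,V^*)$. Then $\iota[\lambda]=h$ by Lemma~\ref{form}. Moreover $\iota h=0$, since $\db\gamma=0$ gives
$$\iota(\gamma|_V)=\pm\db\bigl(\gamma(u)\bigr).$$
Applying $\iota^{m+1}$ to the identity $\lambda^{m+1}=0$ yields
$$(m+1)!\,h^{m+1}=0\qquad\mbox{in }\H^{m+1}(X^0,{\textstyle\bigwedge^{m+1}}V^*).$$

Let $\mathcal{I}\subset\Omega^{m+1}_X$ be the image of the map $\theta\wedge:\Omega^m_X\otimes L^{-1}\rightarrow\Omega^{m+1}_X$. Over $X^0$ it is the kernel of the restriction to $\bigwedge^{m+1}V^*$. Thus $c_1(L)^{m+1}|_{X^0}$ comes from $\H^{m+1}(X^0,\mathcal{I})$.

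We now extend this statement across $\Sigma$. The Koszul complex of $\theta$ is exact in degrees less than $\codim\,\Sigma$, by the de Rham--Saito lemma~\cite{saito}. So on $X$ we have a locally free resolution of length $m$,
$$0\rightarrow L^{-m-1}\rightarrow\Omega^1_X\otimes L^{-m}\rightarrow\cdots\rightarrow\Omega^m_X\otimes L^{-1}\rightarrow\mathcal{I}\rightarrow 0.$$
For a locally free sheaf, the cohomology with support in $\Sigma$ vanishes in degrees less than $2m+3$ (Scheja~\cite{scheja}). It follows that $\H^i_{\Sigma}(X,\mathcal{I})=0$ for $i<m+3$. Consequently restriction to $X^0$ is bijective on $\H^{m+1}(X,\mathcal{I})$ and injective on $\H^{m+1}(X,\Omega^{m+1}_X)$. We conclude that $c_1(L)^{m+1}$ comes from $\H^{m+1}(X,\mathcal{I})$.

Let $g:\tilde{Z}\rightarrow X$ be a resolution of $Z$. Since $g^*\theta=0$, every local section of $\mathcal{I}$ pulls back to zero on $\tilde{Z}$. Hence $g^*c_1(L)^{m+1}=0$.
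\end{prf}

\section{Rational curves of negative degree}

Let $n=\dim X$. Recall that every component of $\mathrm{Hom}(\P^1,X)$ through a point $[f]$ has dimension at least
$$\chi(f^*TX)=n-\deg f^*K_X.$$
If $L$ has negative degree on the curve, this bound improves by one. The argument is a twisted form of Ran's observation~\cite{ran} that a holomorphic two-form annihilates obstructions. It is needed only for curves on which $K_X$ has degree zero.

\begin{lem}
\label{ran}
Let $f:\P^1\rightarrow X$ be a morphism with $\deg f^*L<0$ whose image is not contained in $\Sigma$. Then $\mathrm{Hom}(\P^1,X)$ has dimension at least $n-\deg f^*K_X+1$ at $[f]$.
\end{lem}

\begin{prf}
The tangent space at $[f]$ is $\H^0(f^*TX)$, and the obstructions lie in $\H^1(f^*TX)$. By the usual dimension estimate (see Section~I.2 of~\cite{kollar96}), it is enough to show that they all lie in one hyperplane.

The bundle $\Omega^1_{\P^1}\otimes f^*L$ has no sections. Therefore $\theta$ pulls back to zero, as a relative form, under every deformation of $f$ over an Artin local ring. For a local section $\xi$ of $f^*TX$, the first order variation of the pull-back of $\theta$ in the direction $\xi$ is
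$$D(\xi)=d(\theta_i(\xi))+d\theta_i(\xi,df).$$
This is a well-defined local section of $\Omega^1_{\P^1}\otimes f^*L$, because $f^*\theta=0$.

Let $R'\rightarrow R$ be a small extension of Artin local rings with one-dimensional kernel, and take a deformation of $f$ over $R$. Lift it to $R'$ on each of the two standard affine charts $U_0$ and $U_{\infty}$. The difference of the lifts is a section $\xi$ of $f^*TX$ on $U_0\cap U_{\infty}$, representing the obstruction. The two pull-backs of $\theta$ vanish over $R$, so they define sections $\tau_0$ and $\tau_{\infty}$ of $\Omega^1_{\P^1}\otimes f^*L$ on the respective charts, with
$$\tau_0-\tau_{\infty}=D(\xi).$$
Hence $sD(\xi)$ has zero residue at $0$ for every $s\in\H^0(f^*L^{-1})$.

Now $sD(\xi)=d(s\theta(\xi))+b_s(\xi)$, where
$$b_s(\xi):=s\,d\theta_i(\xi,df)-\theta_i(\xi)\,ds.$$
The expression $b_s$ is $\O$-linear in $\xi$, so it is an element of
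$$\H^0(f^*\Omega^1_X\otimes\Omega^1_{\P^1})=\H^1(f^*TX)^*.$$
An exact form has no residue, so every obstruction is annihilated by $b_s$.

It remains to see that some $b_s$ is non-zero. Since $\deg f^*L<0$, we can choose linearly independent sections $s$ and $s'$. Then
$$s\,b_{s'}(\xi)-s'\,b_s(\xi)=\theta(\xi)\,(s'ds-s\,ds'),$$
which is not identically zero because the curve is not contained in $\Sigma$.
\end{prf}

\begin{prp}
\label{nef}
Under the hypotheses of Theorem~\ref{main}, the line bundle $L$ is nef.
\end{prp}

\begin{prf}
A weak Fano manifold carries a klt boundary $\Delta$ with $-(K_X+\Delta)$ ample. By the Cone Theorem (\cite{km}, Theorem~3.7), its cone of curves is spanned by finitely many extremal rays, each of which contains a rational curve and can be contracted. Suppose that $L$ is negative on one such ray, and let $\psi:X\rightarrow X'$ be its contraction. Then $-L$ is ample on the fibres of $\psi$.

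Take a rational curve of minimal $H$-degree in the ray. Let $S$ be a component of $\mathrm{Hom}(\P^1,X)$ containing its normalization, with the reduced structure. Since $-K_X$ is nef, $\dim S\geq n$. Let $E\subset X$ be the closure of the locus swept out by these curves, let $c$ be its codimension, and let $F$ be a component of a general fibre of $\psi|_E$.

We first show that $E$ is integral. Let $e:\P^1\times S_{\reg}\rightarrow E$ be the evaluation map. The form $e^*\theta$ is a section of $\Omega^1_{\P^1\times S_{\reg}}\otimes e^*L$. On each curve $\P^1\times\{f\}$ this bundle is a sum of line bundles of negative degree, so $e^*\theta=0$. By generic smoothness $\theta$ pulls back to zero on $E_{\reg}$. In particular $c\geq 1$. The subvariety $F$ meets $E_{\reg}$, so it is integral too. As $-L$ is ample on $F$, Lemma~\ref{integral} gives
\begin{equation}
\label{upper}
\dim F\leq m.
\end{equation}

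Next we recall the count behind the inequality of Ionescu and Wi\'sniewski~\cite{wisniewski}. The component $S$ is invariant under $\mathrm{Aut}\,\P^1$, so evaluation at $0$ maps it dominantly to $E$. For general $x\in E$, the maps $f\in S$ with $f(0)=x$ thus form a family of dimension $\dim S-\dim E$. By minimality of the degree and bend-and-break (\cite{debarre}, Proposition~3.2), those which also send $\infty$ to a given point $y\neq x$ form a family of dimension at most one. All of these curves lie in the fibre of $\psi|_E$ through $x$. Therefore
\begin{equation}
\label{lower}
\dim F\geq\dim S-\dim E-1.
\end{equation}

Since $\dim S\geq n$, inequalities (\ref{upper}) and (\ref{lower}) give $c\leq m+1$. Hence $E$ is not contained in $\Sigma$, and we may apply Lemma~\ref{ran} at a general point of $S$, which lies on no other component. This gives $\dim S\geq n+1$, and (\ref{lower}) improves to
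$$\dim F\geq c.$$

Let $x\in F$ be a general point; it is a smooth point of $E$ outside $\Sigma$. The space $T_xE$ is isotropic for $\lambda$ and contains $T_xF$. So the Levi form induces a map
$$T_xF\rightarrow(V_x/T_xE)^*$$
with kernel $T_xF\cap K_x$. The target has dimension $c-1$, so $T_xF\rightarrow T_xX/K_x$ has rank at most $c-1$.

Finally, $E\cap\Sigma$ has codimension at least $2m+3-c\geq c+1$ in $E$. As $F$ comes from a general fibre, the same bound holds for $F\cap\Sigma$ in $F$. Lemma~\ref{bott} with $\rho=c-1$ now gives
$$L^c\cdot H^{\dim F-c}\cdot F=0,$$
which is impossible because $-L$ is ample on $F$.
\end{prf}

\section{The contact quotient}

We now prove Theorem~\ref{main}.

\begin{prf}
By Proposition~\ref{nef}, $L$ is nef, and so $L-K_X$ is nef and big. By the Base Point Free Theorem (\cite{km}, Theorem~3.3), $kL$ is globally generated for all large $k$. We obtain a surjective morphism with connected fibres $\varphi:X\rightarrow B$ onto a normal projective variety, and an ample line bundle $A$ on $B$ with $L\cong\varphi^*A$. Put $b=\dim B$.

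We first descend the form. A general fibre of $\varphi$ is weak Fano, so it has no holomorphic one-forms. Since $L$ is trivial on the fibre, $\theta$ pulls back to zero there. It follows that $\theta=\varphi^*\eta$ for some $A$-valued one-form $\eta$ on the open subset of $B$ over which $\varphi$ is smooth.

Let $\Gamma\subset B$ be a prime divisor and let $Z\subset X$ be a prime divisor dominating it. Near a general point of $Z$ there are local coordinates in which
$$\varphi(x_1,\ldots,x_n)=(x_1^k,x_2,\ldots,x_b),\qquad Z=\{x_1=0\}.$$
A one-form with a pole along $\Gamma$ therefore pulls back to a form with a pole along $Z$. We conclude that $\eta$ is holomorphic on $B_{\reg}$, and that $\theta=\varphi^*\eta$ over $B_{\reg}$.

The form $\eta$ has class $m$, so $b\geq 2m+1$. If $b\geq 2m+2$ then $L^{2m+2}\cdot H^{n-2m-2}>0$. This contradicts Lemma~\ref{bott} with $Z=X$ and $\rho=2m+1$, as $K_x$ has codimension $2m+1$ in $T_xX$ for general $x$. Hence $b=2m+1$, and $\eta\wedge(d\eta)^m$ is a non-zero section of $K_B+(m+1)A$ over $B_{\reg}$.

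Suppose that this section vanishes along a prime divisor $\Gamma$, and again let $Z\subset X$ be a prime divisor dominating $\Gamma$. Let $x\in Z$ be general and put $z=\varphi(x)$. Since $\theta_x\neq 0$ we have $\eta_z\neq 0$, which is already a contradiction if $m=0$. If $m\geq 1$, the Levi form of $\eta$ at $z$ has rank at most $2m-2$. The Levi form of $\theta$ at $x$ is its pull-back, so $K_x$ has codimension at most $2m-1$ in $T_xX$. Lemma~\ref{bott} with $\rho=2m-1$ gives
$$L^{2m}\cdot H^{n-2m-1}\cdot Z=0.$$
But this number is positive, because $Z$ maps onto $\Gamma$, which has dimension $2m$. Thus $\eta$ is a contact form on $B_{\reg}$, and $-K_B=(m+1)A$ is Cartier.

Lastly, $R^i\varphi_*\O_X=0$ for $i>0$ by Kawamata--Viehweg vanishing. By Koll\'ar's theorem (\cite{kollar86}, Theorem~7.1) this implies that $B$ has rational singularities. As $K_B$ is Cartier, they are canonical and Gorenstein.
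\end{prf}

When the Picard number is one we get a version of Jouanolou's theorem for every class.

\begin{cor}
Let $X$ be a Fano manifold of Picard number one, and let $\theta$ be a non-zero twisted one-form of class $m$. Then either $\theta$ is a contact form, or its zero set has a component of codimension at most $2m+2$.
\end{cor}

\begin{prf}
If there is no such component then Theorem~\ref{main} applies. Since $\dim B\geq 1$, the morphism $\varphi$ is finite with connected fibres, and hence an isomorphism.
\end{prf}

The canonical class of the distribution is $K_V:=K_X+L$. Touzet's conjecture predicts that a non-singular foliation of positive rank on a rationally connected manifold has rationally connected leaves, so that its canonical class is not pseudo-effective. In our situation this last conclusion holds without integrability.

\begin{cor}
\label{psef}
Under the hypotheses of Theorem~\ref{main}, if $n\geq 2$ then $K_V$ is not pseudo-effective.
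\end{cor}

\begin{prf}
If $n>2m+1$, then $K_V$ restricts to the canonical class on a general fibre of $\varphi$, which is weak Fano of positive dimension. If $n=2m+1$, then $\varphi$ is birational and $K_V\cdot L^{n-1}=-mL^n<0$.
\end{prf}

\section{Examples}

\subsection{The bound on the codimension}

Let $n\geq 2m+2$, and consider the form
$$\theta=\sum_{i=0}^m(x_{2i}dx_{2i+1}-x_{2i+1}dx_{2i})\in\H^0(\P^n,\Omega^1(2)).$$
It has class $m$, and it vanishes exactly on a linear subspace of codimension $2m+2$. There is no non-constant morphism from $\P^n$ to a variety of dimension $2m+1$. So the bound in Theorem~\ref{main} is sharp for every $m$.

\subsection{A singular contact quotient}

Let $X=\P(\O(2,0)\oplus\O(0,2))$ be the bundle of one-dimensional quotients over $\P^3\times\P^3$, and let $L$ be the tautological bundle. Then $-K_X=2L+\O(2,2)$ is ample. Take a contact form on each factor $\P^3$, compose these with the maps $\O(2,0)\rightarrow L$ and $\O(0,2)\rightarrow L$, and let $\theta$ be the sum.

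The two maps have no common zero, and the two forms involve different factors, so $\theta$ vanishes nowhere. The section ring of $L$ shows that $B$ is the quotient of $\P^7$ by the involution changing the sign of four coordinates. Thus $B$ can be singular, even when $X$ is Fano and $\Sigma$ is empty.

\subsection{A rational threefold}

Let $C$ be an elliptic curve with flat coordinate $z$. Let $Y$ be the minimal resolution of the quotient of $C\times\P^1$ by $(z,w)\mapsto(-z,-w)$. This is a rational elliptic surface, and $K_Y=-G$, where $G$ is a fibre of $w^2:Y\rightarrow\P^1$. Put $X=\P^1\times Y$, with coordinate $y$ on the first factor. Then $-K_X$ is globally generated but not big.

The form
$$\theta=(1+w^4)\,dy+w\,(dz+y^2dw)$$
is invariant under the involution, and it is holomorphic on $\P^1\times C\times\P^1$ after twisting by $\O(2)$ in $y$ and $\O(4)$ in $w$. The forms $w\,dz$ and $w\,dw$ extend holomorphically to the resolution, and the same holds at $w=\infty$. So $\theta$ is a holomorphic form on $X$ with values in $L=\O(2)\boxtimes\O(2G)$.

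Where $1+w^4$ is non-zero as a section of $\O(4)$, the first term does not vanish. Where it is zero, the second term does not vanish, even at $y=\infty$. Hence $V=\ker\theta$ is a subbundle of $TX$. Its canonical class is $K_X+L=G$, which is nef. Thus Corollary~\ref{psef}, and with it Theorem~\ref{main}, fails if $-K_X$ is only assumed to be nef. This example also shows that integrability cannot be dropped from Touzet's conjecture.

\section{Plane fields on Fano threefolds}

By Theorem~\ref{main}, an integrable rank two subbundle of the tangent bundle of a Fano threefold is the relative tangent bundle of a smooth morphism to $\P^1$. We finish by listing the non-integrable ones. Recall that the contact Fano manifolds of dimension three are $\P^3$ and the flag manifold $W\subset\P^2\times\P^2$ (Ye~\cite{ye}), with contact line bundles $\O(2)$ and $\O(1,1)$ respectively.

\begin{thm}
A Fano threefold $X$ has a non-integrable rank two subbundle $V\subset TX$ if and only if it is one of the following:
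\begin{enumerate}
\item the blow-up of $\P^3$ along $k$ disjoint lines, where $0\leq k\leq 3$,
\item $W$, or its blow-up along a smooth curve of bidegree $(1,1)$.
\end{enumerate}
In each case $V$ is the pull-back of a contact structure transverse to the centre of such a blow-up.
\end{thm}

\begin{prf}
Here $m=1$, so Theorem~\ref{main} gives a birational morphism $\varphi:X\rightarrow B$.

Suppose that $\varphi$ contracts a prime divisor $Z$ to a point. Reflexive forms on klt varieties can be pulled back functorially (Kebekus~\cite{kebekus}), so $\theta=\varphi^*\eta$ pulls back to zero on $Z_{\reg}$. Local sections of $V$ are then tangent to $Z$, so their flows preserve $Z$ and its singular locus. Since $V$ has rank two, $Z$ must be smooth with $TZ=V|_Z$. Its normal bundle is therefore $L|_Z$, which is trivial. This is impossible for an exceptional divisor.

So the fibres of $\varphi$ have dimension at most one, and $-K_X$ is ample. By Andreatta and Wi\'sniewski (\cite{aw}, Theorem~4.1), $B$ is smooth and $\varphi$ is the blow-up of a smooth, possibly disconnected or empty, curve $\Gamma$. Thus $B$ is $\P^3$ or $W$.

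At a point of the exceptional divisor, the image of $d\varphi$ is spanned by the tangent line of $\Gamma$ and the corresponding normal direction. Hence $\varphi^*\eta$ has no zeros if and only if $\Gamma$ is everywhere transverse to the contact structure. In that case $\eta$ identifies $T\Gamma$ with $A|_{\Gamma}$, so each component of $\Gamma$ is a rational curve of $A$-degree two.

If $B=\P^3$, the components are lines. The blow-up along at most three disjoint lines is Fano, and a general contact structure is transverse to them. Four disjoint lines have a common transversal, and $-K_X$ is not positive on its proper transform.

If $B=W$, the components have bidegree $(1,1)$, since the fibres of the two projections have $A$-degree one. Each is of the form
$$\{(p,\ell)\in W\;|\;p\in\ell_0,\ p_0\in\ell\},\qquad p_0\notin\ell_0.$$
Such a curve is transverse to the contact structure, because $p$ moves along $\ell_0\neq\ell$. It is cut out by divisors of bidegrees $(1,0)$ and $(0,1)$. So if $Z$ denotes the exceptional divisor, $L-Z$ is globally generated and relatively ample, and $-K_X=L+(L-Z)$ is ample. If there were two components, their images in $\P^2$ would intersect. Some fibre of $W\rightarrow\P^2$ would then meet both, and $-K_X$ would not be positive on its proper transform.
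\end{prf}

\begin{thebibliography}{99}

\bibitem{aw} M. Andreatta and J. A. Wi\'sniewski, {\em A view on contractions of higher dimensional varieties}, Proc. Sympos. Pure Math. {\bf 62}, Part 1 (1997), 153--183.

\bibitem{acm} C. Araujo, M. Corr\^ea, and A. Massarenti, {\em Codimension one Fano distributions on Fano manifolds}, Commun. Contemp. Math. {\bf 20} (2018).

\bibitem{bott} R. Bott, {\em On a topological obstruction to integrability}, Proc. Sympos. Pure Math. {\bf 16} (1970), 127--131.

\bibitem{debarre} O. Debarre, {\em Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem{druel} S. Druel, {\em Regular foliations on weak Fano manifolds}, Ann. Fac. Sci. Toulouse Math. {\bf 26} (2017), 207--217.

\bibitem{dppt} S. Druel, J. V. Pereira, B. Pym, and F. Touzet, {\em Bondal's conjecture in dimension five}, arXiv:2606.03424.

\bibitem{hlw} Z. Hu, K. Liu, and X. Wan, {\em Transverse rational curves and the LeBrun--Salamon conjecture}, arXiv:2610.10410.

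\bibitem{jouanolou} J.-P. Jouanolou, {\em \'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. {\bf 708}, Springer, 1979.

\bibitem{kebekus} S. Kebekus, {\em Pull-back morphisms for reflexive differential forms}, Adv. Math. {\bf 245} (2013), 78--112.

\bibitem{kpsw} S. Kebekus, T. Peternell, A. J. Sommese, and J. A. Wi\'sniewski, {\em Projective contact manifolds}, Invent. Math. {\bf 142} (2000), 1--15.

\bibitem{kollar86} J. Koll\'ar, {\em Higher direct images of dualizing sheaves I}, Ann. of Math. {\bf 123} (1986), 11--42.

\bibitem{kollar96} J. Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{km} J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{martinet} J. Martinet, {\em Classes caract\'eristiques des syst\`emes de Pfaff}, in Lecture Notes in Math. {\bf 392}, Springer, 1974.

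\bibitem{openai} OpenAI, {\em Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{ran} Z. Ran, {\em Hodge theory and deformations of maps}, Compositio Math. {\bf 97} (1995), 309--328.

\bibitem{saito} K. Saito, {\em On a generalization of de Rham lemma}, Ann. Inst. Fourier {\bf 26} (1976), 165--170.

\bibitem{scheja} G. Scheja, {\em Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. {\bf 144} (1961), 345--360.

\bibitem{smiech} R. \'Smiech, {\em Singular contact varieties}, preprint, 2022.

\bibitem{wisniewski} J. A. Wi\'sniewski, {\em On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. {\bf 417} (1991), 141--157.

\bibitem{ye} Y.-G. Ye, {\em Extremal rays and null geodesics on a complex conformal manifold}, Internat. J. Math. {\bf 5} (1994), 141--168.

\end{thebibliography}

\end{document}
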